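\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathfrak d}
\newcommand{\uv}{\mathbf e}
\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Every Identity of the Rogers--Ramanujan Type\\ Has a Full Set of Companions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Identities of the Rogers--Ramanujan type are usually found in sets. We prove
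that they must be. If a $q$-hypergeometric multisum of any rank equals a product
with periodic exponents, modular or not, then every product obtained by
multiplying the residues by a unit is a linear combination, over the rational
functions of $q$, of the same multisum with other linear terms. We also bound the
modulus of the product in terms of the sum. As a consequence, there is an
algorithm which decides whether a given multisum has a product side of any
modulus, and which finds all the companion identities when it does.
\end{abstract}

\section{Introduction}
\subsection{Overview}
There are two Rogers--Ramanujan identities, and this paper explains why there
could not have been only one.

\medskip\noindent\textbf{The Rogers--Ramanujan Identities.}
\emph{For $|q|<1$,}
\begin{equation}\label{RR}
\sum_{n\ge0}\frac{q^{n^2}}{(q;q)_n}=\frac1{(q,q^4;q^5)_\infty},\qquad
\sum_{n\ge0}\frac{q^{n^2+n}}{(q;q)_n}=\frac1{(q^2,q^3;q^5)_\infty},
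\end{equation}
\emph{where $(z;q)_n=\prod_{0\le j<n}(1-zq^j)$ and
$(z_1,\dots,z_s;q)_n=\prod_i(z_i;q)_n$.}
\medskip

The second sum is the first with a different linear term in the exponent. The
second product is the first with its residues multiplied by $2$ modulo $5$. The
pattern recurs in Rogers' identities of modulus $14$ and in the Andrews--Gordon
identities~\cite{An}. Sills~\cite{Si} obtained single identities from a
parametrized Bailey pair, and in six cases completed them to full sets by solving
systems of $q$-difference equations. A recent example is
\[
\sum_{m,n\ge0}\frac{q^{m^2+3mn+3n^2}}{(q;q)_m(q^3;q^3)_n}
=\frac1{(q,q^3,q^6,q^8;q^9)_\infty},
\]
one of the Kanade--Russell conjectures~\cite{KR}, now proved by
Mizuno~\cite{Mi} and Xia~\cite{Xi}. It comes with identities for the residues
$\{2,3,6,7\}$ and $\{3,4,5,6\}$. The pattern persists for products which are not
modular forms: the same double sum gives the residues $\{2,3,5,8\}$, and a
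combination of such sums gives their negatives $\{1,4,6,7\}$.

In these examples the companions were found by experiment or by an argument
special to the family. We show that they always exist.

Let $A$ be a symmetric $r\times r$ integer matrix and put
$Q(n)=\frac12\,n\cdot An$. Let $M_1,\dots,M_r$ be positive integers, let
$\zeta=(\zeta_1,\dots,\zeta_r)$ be a vector of roots of unity, and let $M$ be an
even common multiple of the $M_i$ and of the orders of the $\zeta_i$. For $\mu$ in
$\mathcal L=\frac12(A_{11},\dots,A_{rr})+\Z^r$ put
\begin{equation}\label{F}
F_\mu=F^\zeta_\mu=\sum_{n\in\N^r}
\frac{\zeta_1^{n_1}\cdots\zeta_r^{n_r}\;q^{Q(n)+\mu\cdot n}}
{(q^{M_1};q^{M_1})_{n_1}\cdots(q^{M_r};q^{M_r})_{n_r}},
\end{equation}
where $\N=\{0,1,2,\dots\}$. The exponents are integers. Call $\mu$
\emph{convergent} if they tend to $+\infty$ with $|n|$. We assume that some
$\mu$ is convergent, but not that $A$ is positive definite. Let $V=V(\zeta)$ be
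the span over $\C(q)$ of the $F_\mu$ with $\mu$ convergent. Its dimension
$\kappa$ is finite (Lemma~\ref{list}).

For a periodic function $\varepsilon:\Z\to\Z$ write
\[
\Pi_\varepsilon=\prod_{n\ge1}(1-q^n)^{\varepsilon(n)}.
\]
The \emph{modulus} of $\Pi_\varepsilon$ is the least period of $\varepsilon$. Its
\emph{companions} are the products $\prod_{n\ge1}(1-q^n)^{\varepsilon(dn)}$ with
$d$ prime to the modulus.

\begin{thm}\label{main}
If $\Pi_\varepsilon$ lies in $V$, then so do all its companions. The coefficients
which express them through the $F_\mu$ may be taken in
$\Q(\zeta_1,\dots,\zeta_r)(q)$.
\end{thm}

The sum side also limits the moduli that can occur.

\begin{thm}\label{modulus}
If $\Pi_\varepsilon$ lies in $V$, then its modulus divides
$M\lcm(1,2,\dots,8M\kappa^2)$. If in addition $\varepsilon(-n)=\varepsilon(n)$ for
all $n$, then every prime power $\ell^j$ which divides the modulus and is prime
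to $M$ satisfies
\[
\ell^{j-1}(\ell-1)\le2\kappa .
\]
\end{thm}

For \eqref{RR} we have $\kappa=2$ and $\ell=5$, so the last inequality is
attained. In general it says that a symmetric product whose modulus has a prime
factor $2k+1$ not dividing $M$ requires at least $k$ independent sums. This is
the number of $q$-difference equations used in~\cite{Si}.

Computer searches such as \cite{KR,MSZ} look for a period in finitely many
exponents, and so cannot rule out a product of larger modulus. This can now be
done in principle.

\begin{cor}\label{algorithm}
There is an algorithm which, given a convergent series \eqref{F}, decides whether
it is a monomial times $\Pi_\varepsilon$ for some periodic $\varepsilon$. If it
is, the algorithm finds $\varepsilon$ and an identity for each companion.
\end{cor}

The method applies equally to modular sums which are not single products.

\begin{thm}\label{modular}
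Let $F\in V$ and $\alpha\in\Q$, and put $q=e^{2\pi i\tau}$. Suppose that
$f=q^\alpha F$ is a modular function for a congruence subgroup, holomorphic in the
upper half plane. Then for every $\gamma\in\Gamma_1(M)$ the function
$f(\gamma\tau)$ is a finite sum of terms $q^{\alpha'}F'$ with $\alpha'\in\Q$ and
$F'\in V$.
\end{thm}

\begin{remark}
The shape \eqref{F} is less special than it looks. We have
$(z;p)_k=(z;p)_\infty/(zp^k;p)_\infty$, and Euler's formulas
\begin{equation}\label{euler}
(z;p)_\infty=\sum_{j\ge0}\frac{(-z)^jp^{j(j-1)/2}}{(p;p)_j},\qquad
\frac1{(z;p)_\infty}=\sum_{j\ge0}\frac{z^j}{(p;p)_j}
\end{equation}
then trade a further $q$-factorial in a summand for one more summation and an
infinite product. For instance, Rogers' evaluation of
$\sum q^{n^2}/((q;q^2)_n(q;q)_n)$ becomes
\[
\sum_{m,n\ge0}\frac{(-1)^nq^{(m+n)^2}}{(q;q)_m(q^2;q^2)_n}
=\frac{(q^6,q^8,q^{14};q^{14})_\infty}{(q^2;q^2)_\infty}.
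\]
A $q$-factorial in the numerator leads to a matrix $A$ which is not positive
definite, and this is why such matrices are allowed.
\end{remark}

For the characters of a rational conformal field theory, a symmetry like that of
Theorem~\ref{main} is familiar as Galois symmetry~\cite{CG}. Zagier's examples of
modular Nahm sums~\cite{Za} show the behavior described in
Theorem~\ref{modular}. Modular Nahm sums have been classified in rank
one~\cite{Za} and, in a recent preprint, in rank two~\cite{HB}. Here nothing is
assumed about the rank or the origin of the sum.

The proof has two parts. First we show that, close to the real axis,
$F_\mu(\gamma\tau)$ is very nearly a combination of the $F_\nu(\tau)$ with
coefficients that continue across the axis. This is an approximate form of the
holomorphic quantum modularity of Garoufalidis and Zagier~\cite{GZ}. Garoufalidis
and Wheeler~\cite{GW} proved that property for the generalized $q$-hypergeometric
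equation and for examples from quantum topology, and the idea of deriving it from
Faddeev's quantum dilogarithm comes from this line of work. Second, we use the
integrality of the coefficients to turn an approximate relation into an exact one
over the rational functions. This part follows Siegel's method in transcendence
theory. Measuring growth by the mean of $\log^+|f|$ rather than by its maximum is
an idea taken from Calegari, Dimitrov and Tang~\cite{CDT}.

\subsection{Background}
Write $\e(z)=e^{2\pi iz}$, $q=\e(\tau)$ and $\tau=x+iy$. Fix a positive multiple
$P$ of $M$, and put $t=\e(\tau/P)$ and $J=[1,1+P]$. For
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ put
\[
\sigma=c\tau+d,\qquad \tilde q=\e(\gamma\tau).
\]
Call $\gamma$ \emph{positive} if $c,d>0$. Every coset of $\Gamma(P)$ contains a
positive matrix. Let $U=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$,
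and let $\uv_1,\dots,\uv_r$ be the unit vectors. Inequalities between vectors are
componentwise. The letter $C$ denotes a large constant, not always the same. It
may depend on the series, on $P$ and on $\gamma$, but not on $\tau$ or on the
large integers $L$ and $N$ used below.

Call $\nu\in\mathcal L$ \emph{$C$-deep} (with respect to $L$) if $|\nu|\le CL$ and
\begin{equation}\label{deep}
Q(n)+\nu\cdot n\ge L|n|/C-CL^2\qquad\text{for all real }n\ge0 .
\end{equation}

\begin{lem}\label{cone}
We have $Q(n)\ge0$ for real $n\ge0$. There is a finite set $\mathcal Z$ of nonzero
vectors $v\in\N^r$, each with $Q(v)=0$ and $Av\ge0$, such that
\begin{itemize}
\item every convergent $\mu$ satisfies $\mu\cdot v\ge1$ for all $v\in\mathcal Z$;
\item if $|\nu|\le C_0L$ and $\nu\cdot v\ge L$ for all $v\in\mathcal Z$, then $\nu$
is $C$-deep, with $C$ depending only on $A$ and $C_0$.
\end{itemize}
\end{lem}

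\begin{proof}
Convergence along rational rays gives $Q\ge0$. A zero $v\ge0$ of $Q$ is a
minimum, so $Av\ge0$, with $(Av)_i=0$ whenever $v_i>0$. Conversely, these
conditions give $Q(v)=0$. The zeros therefore form a finite union of rational
polyhedral cones, and we let $\mathcal Z$ be a set of integral generators for
them. For convergent $\mu$, the integer $\mu\cdot v$ must be positive. For the
second assertion, note that $\nu\cdot n\ge2L/C$ at the zeros of $Q$ with $|n|=1$,
and hence $\nu\cdot n\ge L/C$ on a fixed neighborhood of them. In all other
directions $Q(n)\ge|n|^2/C$. Either way \eqref{deep} follows, with a larger $C$.
\end{proof}

The case $L=1$ shows that the exponents of a convergent series \eqref{F} grow at
least linearly.

\begin{definition}
A function $g(\tau)$ is \emph{tame} if the average of $\log^+|g|$ over the
rectangle $x\in J$, $Y\le y\le2Y$ is $O(\log^2Y)$ as $Y\to0$.
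\end{definition}

Sums and products of tame functions are tame, and so is $1/y$. For $p=q^j$,
$|z|=|q|^\alpha$ with $j\ge1$, $\alpha>0$, and for $0\le n\le\infty$, we have
\[
|\log(z;p)_n|\le\sum_{k\ge1}\frac{2|z|^k}{k\,|1-p^k|}.
\]
The mean of $1/|1-p^k|$ over $x$ is $O(\log(1/y))$, uniformly in $k$, so the mean
of the right side is $O(\log^2y)$. Hence $\sup_n|(p;p)_n|^{-1}$ is tame, and so are
the products $(\e(\alpha\tau+\beta);q)_\infty^{\pm1}$ with $\beta$ real. So too is
every convergent $F_\mu$, even with a polynomial in $n$ inserted in the summand.

A positive $\gamma$ maps the rectangle injectively into a bounded part of the
strip $Y/C\le y\le2Y$, with derivative bounded away from zero. Therefore:
\begin{equation}\label{avg}
\parbox{0.84\textwidth}{if $w\ge0$ has period $P$ and has mean at most $m$ on each
horizontal line of that strip, then $w(\gamma\tau)$ has average $O(m)$ over the
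rectangle.}
\end{equation}
In particular $\sup_n|(\tilde q^j;\tilde q^j)_n|^{-1}$ is tame.

We need two results from the literature.

\medskip\noindent\textbf{Faddeev's Quantum Dilogarithm}
(\cite{Fa}, \cite[Appendix A]{AK}, after a change of variables).
\emph{For $\re\sigma>0$ and $-\re\sigma<\re u<1$ let
\[
\Phi(u;\sigma)=\exp\Big(-\int\frac{e^{(u+\sigma)z}}{(e^z-1)(e^{\sigma z}-1)}
\frac{dz}z\Big),
\]
where the path is the real line indented above $0$. The equation
\begin{equation}\label{fe}
\Phi(u+1;\sigma)=(1-\e(u/\sigma))\,\Phi(u;\sigma)
\end{equation}
continues $\Phi$ meromorphically to all $u$, and for $\im\sigma>0$,}
\[
\Phi(u;\sigma)=\frac{(\e((u-1)/\sigma);\e(-1/\sigma))_\infty}
{(\e(u+\sigma);\e(\sigma))_\infty}.
\]

\noindent\textbf{The Tur\'an--Nazarov Inequality} \cite{Na}.
\emph{Let $p$ be a Laurent polynomial with $k$ nonzero terms, and let $E$ be a
subset of the unit circle of normalized measure $|E|>0$. Then every coefficient
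of $p$ has modulus at most $(C/|E|)^{k-1}\sup_E|p|$, where $C$ is an explicit
absolute constant.}
\medskip

In \S\ref{trans} we transform the series $F_\nu$ with $\nu$ deep. In \S\ref{qde},
$q$-difference equations remove this restriction and reduce the result to a fixed
finite list of series. The passage to exact relations is made in \S\ref{indep}.
The results stated above are proved in \S\ref{prod}, and \S\ref{concl} collects
some open questions.

\section{A Transformation Formula}\label{trans}

\begin{thm}\label{transform}
Let $\gamma\in\Gamma_0(M)$ be positive and let $C_0\ge1$. There are constants
$C_1,C$ and a tame function $\Omega$ with the following property. If $L\ge C$ and
$\nu$ is $C_0$-deep, then
\[
\Big|F^\zeta_\nu(\gamma\tau)-\sum_{\mu\ C_1\text{-deep}}
W_{\nu\mu}(\tau)F^{\zeta^d}_\mu(\tau)\Big|\le e^{-L^{3/2}/C}\,\Omega(\tau)
\]
for $x\in J$ and $0<y\le L^{-2}$, where the $W_{\nu\mu}$ are holomorphic and
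bounded by $C$ within distance $L^{-2}$ of $J$.
\end{thm}

The proof rests on two lemmas. For a positive $\gamma\in SL_2(\Z)$ put
\[
\Phi_\gamma(v;\sigma)=
\frac{(\tilde q\e(v/(c\sigma));\tilde q)_\infty}{(q\e(v/c);q)_\infty}.
\]
This is the known extension of $\Phi$ to the modular group; see \cite{RW}. We
derive the properties that we need. Fix $S>1$ and let $\mathcal D$ be the set of
$\sigma$ with $\frac12\le|\sigma|\le S$ and $|\arg\sigma|\le\frac1{10}$.

\begin{lem}\label{phi}
The function $\Phi_\gamma$ continues meromorphically to $v\in\C$, $\re\sigma>0$.
It has at most simple poles, along the lines $v+j\sigma+k=0$ with integers
$j\ge1$, $k\ge0$, and $\Phi_\gamma(0;\sigma)$ is holomorphic and nonzero. For
$\sigma\in\mathcal D$, every $v_0\in\C$ is the center of a circle of radius between
$1$ and $2$ on which $|\Phi_\gamma|\le\exp(C(1+|v_0|^2))$.
\end{lem}

\begin{proof}
For integers $n,k$ put $m=dn-ck$, $k'=ak-bn$ and $u=n\tau+k$. Then
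\begin{equation}\label{coords}
cu=n\sigma-m,\qquad u/\sigma=m\,\gamma\tau+k'.
\end{equation}
Also $q^c=\e(\sigma)$ and $\tilde q^c=\e(-1/\sigma)$. Splitting both infinite
products according to residues modulo $c$, we find
\[
\Phi_\gamma(v;\sigma)=
\prod_{\substack{-c<n,m\le0\\ m\equiv dn\ (\mathrm{mod}\ c)}}
\Phi\Big(\frac{v+n\sigma-m}c;\sigma\Big).
\]
By \eqref{fe}, $\Phi(u;\sigma)$ has at most simple poles, along $u+j\sigma+k=0$
with $j\ge1$, $k\ge0$. Different factors give different lines, and at $v=0$ all
the arguments lie in the strip $-\re\sigma<\re u<1$. This proves the first
assertions.

For $-\frac14\le\re u\le\frac34$, an indentation of radius $1/(C(1+|u|))$ in the
defining integral gives $|\log\Phi|\le C(1+|u|^2)$. Reaching any other $u$ takes
$O(1+|u|)$ applications of \eqref{fe}. Each factor so introduced is at most
$e^{C(1+|u|)}$ and at least $\min(1,\delta)/C$, where $\delta$ is the distance to
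its zeros. Each has $O(1)$ zeros in $|v-v_0|\le3$. Some circle of the stated kind
therefore keeps a distance $1/(C(1+|v_0|))$ from all these zeros, and the bound
holds on it.
\end{proof}

\begin{lem}\label{kernel}
Let $\Lambda\ge1$. There is a holomorphic function $E(v)=E(v;\sigma)$ on
$\C\times\mathcal D$ which vanishes on the lines $v+j\sigma+k=0$ with $j,k\in\N$,
and satisfies
\[
|E(v)-\mathbf 1_{\re v>0}|\le C\exp\big(-\Lambda(\re v)^2+C(\im v)^2\big).
\]
\end{lem}

\begin{proof}
Let
\[
B_0(v)=\prod_{j,k\ge0}(1+\omega_{jk}^3),\qquad
\omega_{jk}=\frac{v-1}{1+j\sigma+k}.
\]
This product vanishes on the given lines. Since $|1+j\sigma+k|\ge1+j/3+k$, we have
$\log|B_0(v)|\le C_2(1+|v|^2)$ for some constant $C_2$.

In the strip $|\re v-1|\le\frac1{10}$ we also have
$\log|B_0(v)|\ge-C_2(1+|v|^2)$. Indeed, a factor with $|\omega_{jk}|\le\frac12$ has
modulus at least $\exp(-2|\omega_{jk}|^3)$. There are $O(1+|v|^2)$ other factors.
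In each of them $\omega_{jk}$ makes an angle at most
$\arcsin\frac15+\frac1{10}<\frac13$ with the imaginary axis, so the factor is
bounded away from zero.

Put $B(v)=e^{-(\Lambda+C_2)v^2}B_0(v)$ and, integrating upwards,
\[
I_\pm(v)=\frac1{2\pi i}\int_{\re z=1\pm1/10}\frac{dz}{B(z)(z-v)}.
\]
Between the two lines $I_+-I_-=1/B$. Hence $E=BI_+$ on $\re v<\frac{11}{10}$ and
$E=1+BI_-$ on $\re v>\frac9{10}$ define a single entire function. As $I_+$ is
bounded for $\re v\le1$ and $I_-$ for $\re v\ge1$, it has the required
properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transform}]
Take $S=c(P+2)+d$ and put
\[
K(v)=E(v+\sigma)-E(v+\sigma-c\sigma).
\]
Let $\Phi_i(v)$ be the function of Lemma~\ref{phi} for the matrix
$\left(\begin{smallmatrix}a&bM_i\\c/M_i&d\end{smallmatrix}\right)$ acting on
$M_i\tau$; this has the same $\sigma$. Since $K$ vanishes on the polar lines of
$\Phi_i$, the function $\psi_i(v)=K(v)\Phi_i(v)/\Phi_i(0)$ is holomorphic in
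$(v,\sigma)$. By \eqref{coords}, for $n\ge0$ and $m\equiv dn\pmod c$,
\begin{equation}\label{swap}
\frac{K(n\sigma-m)}{(\tilde q^{M_i};\tilde q^{M_i})_m}
=\frac{\psi_i(n\sigma-m)}{(q^{M_i};q^{M_i})_n},
\end{equation}
both sides being zero when $m<0$. For $u\in\C^r$ let
\[
\Psi(u)=\e(-cQ(u)/\sigma)\prod_i\psi_i(cu_i),\qquad
\widehat\Psi(\xi)=\int_{\R^r}\Psi(u)\e(-\xi\cdot u)\,du .
\]
If $\Lambda$ is large enough, the two lemmas and the maximum principle give
$|\Psi(u)|\le C\exp(-|\re u|^2+C|\im u|^2)$. Shifting the contour by a small
multiple of $-i\re\xi$ then gives
\begin{equation}\label{fourier}
|\widehat\Psi(\xi)|\le Ce^{-|\re\xi|^2/C}\qquad(|\im\xi|\le1).
\end{equation}
Thus $W_{\nu\mu}=\widehat\Psi(\mu-\nu/\sigma)$ is holomorphic and bounded as
required.

Let $T=\lceil\sqrt L/y\rceil$, and let $\tilde f_m$ be the term of index $m$ in
$F^\zeta_\nu(\gamma\tau)$, taken to be zero unless $m\ge0$. We evaluate
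\[
\Sigma=\sum_{n\in\{0,\dots,T-1\}^r}\ \sum_{m\equiv dn\ (\mathrm{mod}\ c)}
\tilde f_m\prod_iK(n_i\sigma-m_i)
\]
in two ways. Below, $\Omega$ stands for a power of $1/y$ times the suprema of the
reciprocal $q$-factorials in \eqref{F} at $q$ and at $\tilde q$. It is tame. Note
that $|q|^{-CL^2}$ and $|\tilde q|^{-CL^2}$ are bounded.

For fixed $m\ge0$, the sum over $n_i$ telescopes. The lower end contributes
nothing because of the zeros of $E$, and what remains is $E(T_i\sigma-m_i)$ for
some $T_i$ with $T-c<T_i\le T$. This is $O(e^{CL})$, and for $m_i\le T/2$ it is
$1+O(e^{-L^2})$. By \eqref{deep} and $\im\gamma\tau\ge y/C$, the sum of
$|\tilde f_m|$ over $|m|>T/2$ is at most $e^{-L^{3/2}/C}\Omega$. Hence
\[
|\Sigma-F^\zeta_\nu(\gamma\tau)|\le e^{-L^{3/2}/C}\Omega .
\]

Now fix $n$, and use the notation of \eqref{coords} for vectors. From
$m\cdot Au/\sigma-n\cdot Au=-2cQ(u)/\sigma$ we get
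\[
(Q(m)+\nu\cdot m)\gamma\tau=Q(n)\tau+\frac{\nu\cdot u-cQ(u)}\sigma
+\frac{n\cdot Ak-m\cdot Ak'}2-\nu\cdot k'.
\]
Since $c$ is even, $m\equiv n$ and $k'\equiv k+bn\pmod2$. The last two terms
together are therefore congruent to $-\nu\cdot k$ modulo $1$. Also
$\zeta^m=\zeta^{dn}$, because $M$ divides $c$. So by \eqref{swap} the inner sum
in $\Sigma$ equals
\[
\frac{\zeta^{dn}q^{Q(n)}}{\prod_i(q^{M_i};q^{M_i})_{n_i}}
\sum_{k\in\Z^r}\e(-\nu\cdot k)\e(\nu\cdot u/\sigma)\Psi(u),\qquad u=n\tau+k .
\]
By Poisson summation, the sum over $k$ is
$\sum_{\mu\in\mathcal L}W_{\nu\mu}q^{\mu\cdot n}$. Therefore
\[
\Sigma=\sum_{\mu\in\mathcal L}W_{\nu\mu}F_\mu^{<T},
\]
where $F^{<T}_\mu$ is the part of $F^{\zeta^d}_\mu$ in which all $n_i<T$.

Put $\theta=\re(1/\sigma)$, so that $1/(2S)\le\theta\le1$, and $C_1=4SC_0$. As
$Q\ge0$,
\[
Q(n)+\mu\cdot n\ge\theta\,(Q(n)+\nu\cdot n)-|\mu-\theta\nu|\,|n| .
\]
It follows that $\mu$ is $C_1$-deep if $|\mu-\theta\nu|\le L/C_1$, and that
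$|F_\mu^{<T}|\le e^{C\sqrt L|\mu-\theta\nu|}\Omega$ for every $\mu$. By
\eqref{fourier}, the $\mu$ which are not $C_1$-deep contribute at most
$e^{-L^2/C}\Omega$. For each of the $O(L^r)$ others, \eqref{deep} gives
$|F^{\zeta^d}_\mu-F_\mu^{<T}|\le e^{-L^{3/2}/C}\Omega$. The theorem follows.
\end{proof}

Products transform exactly. For $(\alpha,\beta)\in(\frac1P\Z/\Z)^2$, represented
with $0<\alpha\le1$ and $0\le\beta<1$, put
$[\alpha,\beta]=(\e(\alpha\tau+\beta);q)_\infty$. For an integer-valued function
$\dd$ on this group put
\[
\Pi[\dd]=\prod_{\alpha,\beta}[\alpha,\beta]^{\dd(\alpha,\beta)},\qquad
(\dd\gamma)(\alpha,\beta)=\dd\big((\alpha,\beta)\gamma^{-1}\big).
\]

\begin{prop}\label{prodtrans}
If $\gamma$ is positive, then $\Pi[\dd](\gamma\tau)=\phi(\tau)\,\Pi[\dd\gamma](\tau)$,
where $\phi\not\equiv0$ continues meromorphically to $\re\tau>0$.
\end{prop}

\begin{proof}
In $\Phi_\gamma$ put $v=c\sigma((\alpha-1)\gamma\tau+\beta)$, which is an affine
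function of $\tau$. The numerator becomes $[\alpha,\beta](\gamma\tau)$. The
denominator becomes $[(\alpha,\beta)\gamma](\tau)$ times a nonzero rational
function of $t$. (A factor could vanish identically only for
$(\alpha,\beta)=(1,0)$, and then $v=0$ and none does.) Now apply Lemma~\ref{phi}.
\end{proof}

\section{$q$-difference equations}\label{qde}

\begin{definition}
A \emph{slow coefficient} is a function $h(\tau)$, depending on $L$, with the
following property. For each large $L$ there is a set $X_L\subset J$, whose
complement in $J$ has measure at most $C/L$, such that $h$ is holomorphic and
bounded by $L^{CL}$ within distance $L^{-C}$ of $X_L$. We write
$f\prec(g_1,\dots,g_s)$ if there are slow coefficients $h_j$, with a common $X_L$,
and a tame function $\Omega$ independent of $L$, such that for all large $L$
\[
\Big|f-\sum_jh_jg_j\Big|\le e^{-L^{3/2}/C}\,\Omega
\qquad(x\in X_L,\ 0<y\le L^{-C}).
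\]
\end{definition}

The slow coefficients form a ring, which contains every fixed function
meromorphic near $J$. So the $f$ with $f\prec(g_1,\dots,g_s)$ form a vector space
over such functions. Moreover, the $g_j$ may be replaced by any list whose span
over $\C(t)$ contains them.

\begin{thm}\label{local}
Let $\gamma\in\Gamma_0(M)$ be positive and let $F\in V(\zeta)$. Then
$F(\gamma\tau)\prec(g_1,\dots,g_s)$, where $g_1,\dots,g_s$ is either the list
given by Lemma~\ref{list} for $\zeta^d$, or any basis of $V(\zeta^d)$.
\end{thm}

The first of the next two lemmas moves a given series to deep ones, and the
second brings deep series back.

\begin{lem}\label{godeep}
Fix a convergent $\mu_0$. For every $L$, the series $F_{\mu_0}$ is a sum of at
most $C^L$ terms $\omega q^jF_\nu/\prod_i(1-q^{k_i})$. Here $\omega$ is a root of
unity, $|j|\le CL^2$, the product has at most $CL$ factors, $1\le k_i\le CL$, and
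$\nu$ is $C$-deep.
\end{lem}

\begin{proof}
Termwise subtraction gives the usual equations
\begin{equation}\label{three}
F_\mu=F_{\mu+M_i\uv_i}+\zeta_iq^{\mu_i+A_{ii}/2}F_{\mu+A\uv_i}.
\end{equation}
The moves $\mu\mapsto\mu+M_i\uv_i$ and $\mu\mapsto\mu+A\uv_i$ preserve convergence,
and by Lemma~\ref{cone} they decrease no $\mu\cdot v$ with $v\in\mathcal Z$.

Fix a convergent $\mu$ and $v\in\mathcal Z$. Write $\equiv$ for equality up to
boundedly many terms $\omega q^jF_{\mu'}$, where $j=O(1+|\mu|)$, the vector $\mu'$
is reached from $\mu$ in boundedly many moves, and $\mu'\cdot v>\mu\cdot v$. If
$v_i>0$, the first term on the right of \eqref{three} is of this kind. Using
\eqref{three} $Mv_i$ times for each such $i$, we obtain
\[
F_\mu\equiv\zeta^{Mv}q^{Q(Mv)+M\mu\cdot v}F_{\mu+MAv}=q^{M\mu\cdot v}F_{\mu+MAv}.
\]
If $(Av)_i>0$, the second term is of this kind. Using \eqref{three}
$M(Av)_i/M_i$ times for each such $i$, we obtain $F_\mu\equiv F_{\mu+MAv}$. Hence
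$(1-q^{M\mu\cdot v})F_\mu\equiv0$, and here $\mu\cdot v\ge1$.

Starting from $\mu_0$, apply this step $L$ times for each $v\in\mathcal Z$. Every
resulting $\nu$ has $|\nu|\le CL$ and $\nu\cdot v\ge L$ for all $v\in\mathcal Z$,
so it is deep by Lemma~\ref{cone}.
\end{proof}

\begin{lem}\label{list}
There are tame series $g_1,\dots,g_s$ such that for every convergent $\mu$
\[
F_\mu=\sum_jR_{\mu j}(q)\,g_j,\qquad R_{\mu j}\in\C(q).
\]
In particular $\kappa\le s$. Further, there are nonzero Laurent polynomials
$\pi_\xi(q)$ $(\xi\in\mathcal L)$, with boundedly many terms, coefficients in a
fixed finite set, and exponents $O(1+|\xi|)$, which have the following property.
If $|\mu|=O(L)$, then $R_{\mu j}$ is a Laurent polynomial, bounded by $C^L$ for
$|\log|q||\le1/L$, divided by a product of $O(L)$ factors $\pi_\xi$ with
$|\xi|=O(L)$.
\end{lem}

\begin{proof}
Fix a convergent $\mu_0$, let $f_n$ be the term of index $n$ in $F_{\mu_0}$, and
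put $\mathsf F(z)=\sum f_nz_1^{n_1}\cdots z_r^{n_r}$. We first find a
$q$-difference equation in each $z_i$, by the counting argument of Wilf and
Zeilberger~\cite{WZ}. For $0\le j,k_1,\dots,k_r\le D$, the coefficient of $z^n$ in
$z^k\mathsf F(q^{j\uv_i}z)$ is $f_n$ times a Laurent polynomial of degree $O(D)$ in
$q^{n_1},\dots,q^{n_r}$. This holds for all $n\in\N^r$, since the polynomial
vanishes when some $n_l<k_l$. We have $(D+1)^{r+1}$ polynomials in a space of
dimension $O(D^r)$ over $\Q(\zeta)(q)$, so they are dependent for large $D$. This
gives an equation of some order $d_i\ge1$ with nonzero first and last
coefficients.

Let $\mathbf F(z)$ be the vector of the $\mathsf F(q^kz)$ with $0\le k_i<d_i$ for
all $i$. Then there are a nonzero polynomial $p(z,q)$ and polynomial matrices
$B_i^\pm(z,q)$ with
\begin{equation}\label{system}
p\,\mathbf F(q^{\uv_i}z)=B_i^+\mathbf F(z),\qquad
p\,\mathbf F(z)=B_i^-\mathbf F(q^{\uv_i}z).
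\end{equation}
Call $\xi\in\mathcal L$ \emph{singular} if $p(q^{\xi-\mu_0},q)$ vanishes
identically. Two monomials of $p$ must then give the same power of $q$. So the
singular points lie on finitely many hyperplanes with normals $k-k'$, where $z^k$
and $z^{k'}$ are distinct powers of $z$ in $p$. Choose $w\in\N^r$ so that none of
$w,w+\uv_1,\dots,w+\uv_r$ is orthogonal to any such $k-k'$.

Let $z_\xi=q^{\xi-\mu_0}e^{\eta w}$ componentwise, with $\eta$ a formal variable.
The numbers $k\cdot w$ are distinct, so by Vandermonde's determinant
$p(z_\xi,q)$ vanishes at $\eta=0$ to bounded order. Let $\pi_\xi$ be its first
nonzero Taylor coefficient. It has the form stated.

Write $\mu-\mu_0$ as an integer combination of $w,w+\uv_1,\dots,w+\uv_r$, with
coefficients $O(|\mu-\mu_0|)$. Walk from $\mu_0$ to $\mu$ by adding these vectors,
those with positive coefficients first, and realize each vector by a fixed
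monotone pattern of unit steps. Each vertex $\xi$ of the walk satisfies
$\xi\ge\mu_0$ or $\xi\ge\mu$, and so is convergent. The vertices form boundedly
many arithmetic progressions, each meeting each hyperplane at most once. So only
boundedly many vertices are singular.

Applying \eqref{system} along the walk gives
$\Delta(\eta)\mathbf F(z_\mu)=\mathbf B(\eta)\mathbf F(z_{\mu_0})$. Here $\Delta$ is
the product of the $p(z_\xi,q)$ over the lower endpoints $\xi$ of the steps, and
$\mathbf B$ is the corresponding product of matrices. The order $j$ of $\Delta$ at
$\eta=0$ is at most a constant $j_0$. Comparing coefficients of $\eta^j$, we see
that $F_\mu\prod\pi_\xi$ is the coefficient of $\eta^j$ in one entry of
$\mathbf B(\eta)\mathbf F(z_{\mu_0})$.

Take for the $g$'s the Taylor coefficients of order at most $j_0$ of the entries
of $\mathbf F(z_{\mu_0})$. They are convergent series \eqref{F} with a polynomial
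inserted, hence tame. Finally, if $|\mu|=O(L)$, $|\log|q||\le1/L$ and $|\eta|\le1$,
then $\mathbf B$ is a product of $O(L)$ bounded matrices, and Cauchy's estimate
bounds its Taylor coefficients by $C^L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
It suffices to treat $F=F_{\mu_0}$. Apply Lemma~\ref{godeep} at $\tilde q$, then
Theorem~\ref{transform} to each deep series, and then Lemma~\ref{list} at $q$.

The denominators which arise are products of $O(L)$ factors, drawn from a stock
of $O(L^r)$ polynomials $1-\tilde q^k$ and $\pi_\xi(q)$. By the Tur\'an--Nazarov
inequality, all of these have modulus at least $2L^{-C}$ for $\tau\in J$ outside a
set of measure $C/L$. Let $X_L$ be the rest of $J$. Their derivatives are $O(L)$,
so they have modulus at least $L^{-C}$ within distance $L^{-C-2}$ of $X_L$. There
all the coefficients are bounded by $L^{O(L)}$, and the total error is at most
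$L^{O(L)}e^{-L^{3/2}/C}\Omega$. This proves the theorem for the first list.

For the second, fix a $\C(q)$-linear projection from the span of the $g_j$ onto
$V(\zeta^d)$. The equations of Lemma~\ref{list} remain true when the $g_j$ are
replaced by their projections, so the same proof applies.
\end{proof}

\section{From Approximate to Exact Relations}\label{indep}

\begin{definition}
A series $f\in\C((t))$, convergent for $0<|t|<1$, is \emph{admissible} if it is
tame and there is one finite list of tame functions $g_j$ such that
$f(U^{kP}\tau)\prec(g_1,\dots,g_s)$ for every $k\ge1$. Let $\mathcal A$ be the span
over $\C$ of the admissible series with integer coefficients.
\end{definition}

The admissible series form a module over $\C[t,t^{-1}]$. Every convergent $F_\mu$
and every $\Pi[\dd]$ is admissible, by Theorem~\ref{local} and
Proposition~\ref{prodtrans}. These series have coefficients in $\Z[\e(1/P)]$, and
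their Galois conjugates are series of the same kind. Their coordinates in an
integral basis are linear combinations of the conjugates, hence admissible. So
$F_\mu$ and $\Pi[\dd]$ belong to $\mathcal A$.

\begin{thm}\label{descent}
If $f,g_1,\dots,g_s\in\mathcal A$ and $f\prec(g_1,\dots,g_s)$, then $f$ lies in the
span of $g_1,\dots,g_s$ over $\C(t)$.
\end{thm}

We first show that a linear form in admissible series cannot vanish to very high
order. We then show that an approximate relation would produce one that does.

\begin{lem}\label{zero}
Let $f_0,\dots,f_m\in\Z[[t]]$ be admissible. There is an $N_0$ such that for
$N\ge N_0$ no series $R=\sum_jp_j(t)f_j$ has order exactly $N$ at $t=0$, if the
polynomials $p_j$ have degree at most $\sqrt N$ and Gaussian integer coefficients
of modulus at most $\exp(\log^3N)$.
\end{lem}

\begin{proof}
Let $g_1,\dots,g_s$, with $s\ge1$, be a list which serves for all the $f_j$, and
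put $\gamma_k=U^{kP}$ for $1\le k\le s+1$. Suppose that $R=t^NG$ with $G(0)\ne0$ and
$N$ large. Put
\[
\lambda=\log N,\qquad L=\lceil\lambda^3\rceil,\qquad Y=\lambda^{7/2}/N .
\]

\emph{The size of $R$.} For a function holomorphic in $|t|<1$, the mean of
$\log^+$ of its modulus on a horizontal line does not increase with $y$. Since the
$f_j$ are tame, it follows that the mean of $\log^+|G|$ is $O(L)$ on the line
$y=1/N$, and hence on all higher lines. The mean of $\log|G|$ is at least
$\log|G(0)|\ge0$. So $|\log|G||$ has mean $O(L)$ on every line $y\ge1/N$.

Let $X_L$ and $\Omega\ge1$ serve for all the relations
$f_j(\gamma_k\tau)\prec(g_1,\dots,g_s)$, and enlarge $\Omega$ so that it dominates
the $|g_j|$. By \eqref{avg}, the function
\[
Z(\tau)=\log\Omega(\tau)+\sum_k\big|\log|G(\gamma_k\tau)|\big|
\]
has average $O(L)$ over $x\in J$, $Y\le y\le2Y$. We may therefore fix $x\in X_L$
so that $Z$ has average $O(L)$ on the segment $\tau=x+iY\theta$, $1\le\theta\le2$.
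Discard the $\theta$ at which $Z>L\log L$; they have measure $O(1/\log L)$. For
the others,
\begin{equation}\label{size}
\log|R(\gamma_k\tau)|=-\rho_k\lambda^{7/2}\theta+O(L\log L),\qquad
\rho_k=\frac{2\pi}{P(kPx+1)^2}.
\end{equation}
The $\rho_k$ differ from one another by at least $1/C$.

\emph{An auxiliary function.} The functions $p_j(\e(\gamma_k\tau/P))$ are
$O(e^{2L})$ on the disc $|\theta|\le N^{1/3}$. So for the remaining $\theta$,
\[
R(\gamma_k\tau)=\sum_{j=1}^sh_{kj}(\theta)g_j(\tau)+O(e^{-L^{3/2}/C}),
\]
where the $h_{kj}$ are holomorphic and bounded by $L^{CL}$ on that disc.

Choose polynomials $w_1,\dots,w_{s+1}$ in $\theta$, of degree less than $sL$ and
not all zero, such that each $\sum_kw_kh_{kj}$ vanishes to order $(s+1)L-1$ at
$\theta=0$. This is possible because there are more unknowns than equations.
Normalize so that the largest coefficient has modulus $1$. By Schwarz's lemma,
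$|\sum_kw_kh_{kj}|\le L^{CL}N^{-L/3}$ for $|\theta|\le2$. Hence, for the remaining
$\theta$,
\begin{equation}\label{upper}
\Big|\sum_kw_k(\theta)R(\gamma_k\tau)\Big|\le e^{-\lambda^4/4}.
\end{equation}

\emph{A lower bound.} Consider only the $k$ with $w_k\ne0$, and let $e^{a_k}$ be
the largest modulus of a coefficient of $w_k$. Discard the $\theta$ within $L^{-2}$
of a root of some $w_k$; they have measure $O(1/L)$. Every root $z$ now satisfies
$|\theta-z|\ge\max(1,|z|)/(4L^2)$, and so $\log|w_k(\theta)|=a_k+O(L\log L)$.

Finally, discard the $\theta$ at which two of the linear functions
$a_k-\rho_k\lambda^{7/2}\theta$ differ by less than $\lambda^{13/4}$; they have
measure $O(\lambda^{-1/4})$. For large $N$ some $\theta$ survives. Since
$L\log L=o(\lambda^{13/4})$, \eqref{size} shows that at this $\theta$ one term of
the sum in \eqref{upper} exceeds twice the sum of the moduli of the others. As
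some $a_k$ is $0$, that term has modulus at least $e^{-C\lambda^{7/2}}$. This
contradicts \eqref{upper}.
\end{proof}

\begin{lem}\label{box}
Let $f_0,\dots,f_m\in\Z[[t]]$ be admissible. Suppose that there are $m$ tame
functions $g_j$ such that $f_l\prec(g_1,\dots,g_m)$ for every $l$. Then the $f_l$
are linearly dependent over $\C(t)$.
\end{lem}

\begin{proof}
Let $h_{lj}$ be the slow coefficients in these relations. They are holomorphic
and bounded by $L^{CL}$ within distance $\rho=L^{-C}$ of $X_L$. Let $\Omega\ge1$ be
a tame function which serves for the relations and dominates all $|f_l|$ and
$|g_j|$. For large $L$ put
\[
H=L^{6/5},\qquad D=\lceil L^2/\rho\rceil,\qquad \delta=\frac1{3m+3},\qquad
D'=(1+\delta)D .
\]
To polynomials $p_0,\dots,p_m$ of degree less than $D$, with Gaussian integer
coefficients of modulus at most $e^H$, attach the functions
\[
u_j(\tau)=\e(-D\tau/(2P))\sum_lp_l(t)h_{lj}(\tau)\qquad(1\le j\le m).
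\]
Within distance $\rho$ of $X_L$ we have $|u_j|\le e^{H+o(H)}e^{\pi D|y|/P}$.

Call the points of $(P/D')\Z$ within distance $\rho$ of $X_L$ \emph{nodes}. There
are at most $(1+o(1))D'$ of them. To within $e^{-\delta H}$, the values of the $u_j$
at the nodes admit at most
\[
\exp\big((2m(1+\delta)^2+o(1))DH\big)
\]
possibilities. The tuples $(p_l)$ with coefficients of modulus at most $e^H/2$
number $\exp((2m+2+o(1))DH)$, and $m(1+\delta)^2<m+1$. Subtracting two tuples, we
obtain a nonzero one for which $|u_j|\le e^{-\delta H}$ at all the nodes.

We extend this bound to $\tau=x+iy$ with $x\in X_L$ and $0<y\le1/D$. Put
$\Lambda=\delta D/(P\rho)$, and integrate
\[
\frac{u_j(z)\,e^{-\Lambda(z-x)^2}}{z-\tau}\cdot
\frac{\sin(\pi D'\tau/P)}{\sin(\pi D'z/P)}
\]
around a circle with center $x$ and radius between $\rho/2$ and $\rho$, chosen to
keep a distance $P/(4D')$ from $(P/D')\Z$. On this circle
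\[
|\sin(\pi D'z/P)|\ge e^{\pi D'|\im z|/P}/C,\qquad
|e^{-\Lambda(z-x)^2}|\le e^{-\Lambda\rho^2/4+2\delta D|\im z|/P}.
\]
So the integral is at most $e^{H+o(H)-L^2/C}$. The residue at each node is
$O(e^{-\delta H})$, and the residue at $\tau$ is $u_j(\tau)e^{\Lambda y^2}$. Hence
$|u_j(\tau)|\le e^{-\delta H+o(H)}$.

Put $R=\sum_lp_lf_l$ and $Y=\exp(-L^{2/5})$. On the rectangle $x\in J$,
$Y\le y\le2Y$, we now have $|R|\le e^{-\delta H+o(H)}\Omega$ when $x\in X_L$, and
$|R|\le e^{H+o(H)}\Omega$ everywhere. The average of $\log\Omega$ is $O(L^{4/5})$. So
the average of $\log|R|$ is at most $-\delta H/2$.

Suppose that $R\ne0$, and let $N$ be its order. The leading coefficient has
modulus at least $1$, so by Jensen's inequality the same average is at least
$-4\pi NY/P$. Thus $N\ge1/Y$. It follows that $D\le\sqrt N$ and $H\le\log^3N$,
which for large $L$ contradicts Lemma~\ref{zero}. So $R=0$.
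\end{proof}

\begin{proof}[Proof of Theorem~\ref{descent}]
The series $f,g_1,\dots,g_s$ lie in a vector space $W$ over $\C(t)$ which has a
basis of admissible series $f_0,\dots,f_m\in\Z[[t]]$. If the theorem fails, some
hyperplane $W'\subset W$ contains the $g_j$ but not $f$. Choose a basis
$g_1',\dots,g_m'$ of $W'$ consisting of polynomial combinations of the $f_l$. These
are tame. Since $W=W'+\C(t)f$ and $f\prec(g'_1,\dots,g'_m)$, we have
$f_l\prec(g'_1,\dots,g'_m)$ for every $l$. This contradicts Lemma~\ref{box}.
\end{proof}

\section{Product Theorems}\label{prod}

\subsection{Companions}
Suppose that $\Pi_\varepsilon\in V(\zeta)$. Take for $P$ a common multiple of $M$
and the modulus. Since $(q^j;q^P)_\infty=\prod_{k\bmod P}[j/P,k/P]$ for
$1\le j\le P$, we have
\[
\Pi_\varepsilon=\Pi[\dd],\qquad\text{where}\quad\dd(j/P,k/P)=\varepsilon(j).
\]

\begin{prop}\label{orbit}
For every $\gamma\in\Gamma_0(M)$, the product $\Pi[\dd\gamma]$ lies in the span of
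$V(\zeta^d)$ over $\C(t)$.
\end{prop}

\begin{proof}
Only the class of $\gamma$ modulo $P$ matters, so we may take $\gamma$ positive.
Choose a basis $g_1,\dots,g_s$ of $V(\zeta^d)$ among the $F_\mu^{\zeta^d}$. By
Proposition~\ref{prodtrans} and Theorem~\ref{local},
\[
\Pi[\dd\gamma]=\phi^{-1}\,\Pi_\varepsilon(\gamma\tau)\prec(g_1,\dots,g_s).
\]
Now apply Theorem~\ref{descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may alter $d$ by a multiple of the modulus so that it is prime to $P$. Choose
$\gamma\equiv\operatorname{diag}(d^{-1},d)\pmod P$. Then $\Pi[\dd\gamma]$ is the
companion with exponents $\varepsilon(dn)$. By Proposition~\ref{orbit} it is a
combination of the $F_\mu^{\zeta^d}$ with coefficients in $\C(t)$. Averaging over
the substitutions $t\mapsto\e(k/P)t$ puts the coefficients in $\C(q)$.

After clearing denominators, the relation is a system of linear equations over
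$\Q(\zeta)$ in finitely many unknowns. So the coefficients may be taken in
$\Q(\zeta)(q)$. Finally, apply the automorphism of $\Q(\zeta)$ which sends
$\zeta^d$ to $\zeta$. It fixes the companion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modular}]
Choose $P$ so that $P\alpha\in\Z$ and $f$ is invariant under $\Gamma(P)$. A modular
function for $\Gamma(P)$ which is holomorphic in the upper half plane is a cusp
form divided by a power of $q(q;q)_\infty^{24}$. It is therefore tame, and it is
admissible because $U^P$ fixes it. The cusp forms for $\Gamma(P)$ of any weight at
least $2$ have a basis in $\Z[[t]]$ \cite[Theorem 3.52]{Sh}. Hence
$f(\gamma\tau)\in\mathcal A$.

We may take $\gamma$ positive, and $\zeta^d=\zeta$. Since
$f(\gamma\tau)=\e(\alpha\gamma\tau)F(\gamma\tau)$, Theorems~\ref{local}
and~\ref{descent} put $f(\gamma\tau)$ in the span of $V$ over $\C(t)$. This span is
$V+tV+\dots+t^{P-1}V$.
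\end{proof}

\subsection{The modulus}
We detect the period of $\varepsilon$ from the growth of the product at the cusps.
With $\Li_2(z)=\sum_{k\ge1}z^k/k^2$, put
\[
\mathcal V_\dd(a,c)=\sum_{\alpha,\beta}\dd(\alpha,\beta)\Li_2(\e(\alpha a+\beta c)).
\]
This depends only on $(a,c)$ modulo $P$, and
$\mathcal V_{\dd U^k}(a,c)=\mathcal V_\dd(a,c+ka)$. Let $\gamma\in SL_2(\Z)$ have
first column $(a,c)$ with $c>0$. Then, for any $\dd$,
\begin{equation}\label{cusp}
\log\Pi[\dd](\gamma w)=\frac{iw}{2\pi}\mathcal V_\dd(a,c)+o(|w|)
\end{equation}
as $w\to\infty$ along a ray in the upper half plane. To see this, divide
$\log(z;q)_\infty=-\sum_kz^k/(k(1-q^k))$ by $w$ and use
$\gamma w-a/c\sim-1/(c^2w)$. The terms are uniformly $O(k^{-2})$, and only those
with $c\mid k$ survive in the limit. Note that every pair $(a,c)$ with $a$ prime
to $P$ is congruent modulo $P$ to such a first column.

Now let $\dd$ correspond to $\varepsilon$ as above, and write
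$\mathcal V=\mathcal V_\dd$.

\begin{lem}\label{period}
If $c\mapsto\mathcal V(a,c)$ has period $P_0$ for every $a$ prime to $P$, then
$\varepsilon$ has period $P_0$.
\end{lem}

\begin{proof}
Replacing $P_0$ by $\gcd(P_0,P)$, we may assume that $P_0$ divides $P$. For
$\omega^P=1$ put
\[
\hat\varepsilon(\omega)=\frac1P\sum_{j\bmod P}\varepsilon(j)\omega^j,\qquad
v(\omega)=\sum_{k\ge1}\frac{\hat\varepsilon(\omega^k)}{k^2}.
\]
The relation $\sum_{\omega^n=1}\Li_2(\omega z)=\Li_2(z^n)/n$ gives
$\mathcal V(a,c)=g^2v(\e(a/g))$, where $g=\gcd(c,P)$.

Let $\ell$ be a prime, and let $\omega$ have order $g\mid P$, where $\ell$ divides
$g$ to a higher power than it divides $P_0$. Write $\omega=\e(a/g)$ with $a$ prime
to $P$. By the Chinese remainder theorem there is a $c\equiv g\pmod{P_0}$ with
$\gcd(c,P)=g/\ell$. Hence $v(\omega)=\ell^{-2}v(\omega^\ell)$. The same holds for
$\omega^k$ whenever $\ell\nmid k$. By M\"obius inversion,
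\[
\hat\varepsilon(\omega)=\sum_{\ell\nmid k}\frac{\mu(k)}{k^2}
\big(v(\omega^k)-\ell^{-2}v(\omega^{k\ell})\big)=0,
\]
where $\mu(k)$ is the M\"obius function. So $\hat\varepsilon$ is supported on the
$P_0$th roots of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{modulus}]
We find periods in $c$ for the real and imaginary parts of $\mathcal V(a,c)$,
where $a$ is prime to $P$.

\emph{The real part.} If $\varepsilon$ is even, put $\varepsilon^+=\varepsilon$ and
$\kappa^+=\kappa$. Otherwise put $\varepsilon^+(n)=\varepsilon(n)+\varepsilon(-n)$
and $\kappa^+=\kappa^2$. Let $\dd^+$ correspond to $\varepsilon^+$. Then
$\mathcal V_{\dd^+}$ is $\re\mathcal V$ or $2\re\mathcal V$. By Theorem~\ref{main}
with $d=-1$ and Proposition~\ref{orbit}, the products $\Pi[\dd^+\gamma]$ with
$\gamma\in\Gamma_1(M)$ span a space of dimension at most $\kappa^+$ over $\C(t)$.

For a suitable rational $\alpha$, the function
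$f=q^\alpha\Pi[\dd^+]/(q;q)_\infty^{\varepsilon^+(0)}$ is a quotient of weight zero
of ordinary and generalized eta functions. It is thus a modular function for some
$\Gamma(P')$ with $P\mid P'$. Its square is a constant times the product of the
Siegel functions indexed by the nonzero $(\alpha',\beta')$, with exponents
$\dd^+(\alpha',\beta')$. Up to constants, $\gamma$ permutes these functions by
acting on the index \cite[Chapter 2, \S1]{KL}. Therefore
\begin{equation}\label{siegel}
f(\gamma\tau)=\text{const}\cdot q^{\alpha_\gamma}\,\Pi[\dd^+\gamma]\big/
(q;q)_\infty^{\varepsilon^+(0)},\qquad P'\alpha_\gamma\in\Z .
\end{equation}

Modular functions $f_j$ for $\Gamma(P')$ which are independent over $\C$ are
independent over $\C(q^{1/P'})$. Indeed, if $\sum p_j(q^{1/P'})f_j(\tau)=0$, then
for fixed $\tau$ the polynomial $\sum p_j(z)f_j(\tau)$ has the infinitely many roots
$\e(\gamma\tau/P')$ with $\gamma\in\Gamma(P')$. So the span $W$ over $\C$ of the
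$f(\gamma\tau)$ with $\gamma\in\Gamma_1(M)$ has dimension at most $\kappa^+$.

The finite group $\Gamma_1(M)/\Gamma(P')$ acts on $W$. In it, $U^M$ is conjugate
to $U^{Mu^2}$ for every unit $u$ modulo $P'$ with $u\equiv1\pmod M$. The
eigenvalues of $U^M$ are therefore stable under $\omega\mapsto\omega^{u^2}$. Let $m$
be the order of $U^M$ on $W$, and let $\ell^j$ be a prime power dividing $m$. Some
eigenvalue has order divisible by $\ell^j$, so the $u^2$ fall into at most
$\kappa^+$ classes modulo $\ell^j$. The $u$ fill at least $\ell^j/(2M)$ classes and
squaring is at most four to one. If $\ell\nmid M$, then $\ell$ is odd and the $u$
fill all the unit classes. Hence
\begin{equation}\label{order}
\ell^j\le8M\kappa^+,\qquad\text{and}\qquad
\ell^{j-1}(\ell-1)\le2\kappa^+\quad\text{if }\ell\nmid M.
\end{equation}
By \eqref{siegel}, $\Pi[\dd^+U^{mM}]=\Pi[\dd^+]$. So by \eqref{cusp},
$\re\mathcal V(a,c)$ has period $mM$ in $c$.

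If $\varepsilon$ is even, then $\mathcal V$ is real. The modulus then divides $mM$
by Lemma~\ref{period}, and \eqref{order} gives the second assertion of the
theorem.

\emph{The imaginary part.} By Proposition~\ref{orbit}, the $\kappa+1$ products
$\Pi_k=\Pi[\dd U^{kM}]$ with $0\le k\le\kappa$ are dependent over $\C(t)$. Take a
relation $\sum_{k\in I}p_k(t)\Pi_k=0$ with nonzero polynomials $p_k$ and with $I$
minimal. Fix two elements $k_0<k_1$ of $I$.

Let $\gamma\in\Gamma(P)$ be positive. By Proposition~\ref{prodtrans}, the
substitution $\tau\mapsto\gamma\tau$ multiplies $p_k\Pi_k$ by a function $\phi_k$
meromorphic in $\re\tau>0$. Hence
\[
\sum_{k\in I,\ k\ne k_0}(\phi_k-\phi_{k_0})\,p_k\Pi_k=0 .
\]
If some $\phi_k$ differed from $\phi_{k_0}$, we could solve for $\Pi_k$, and
Theorem~\ref{descent} would contradict the minimality of $I$. So
$\Theta=p_{k_1}\Pi_{k_1}/(p_{k_0}\Pi_{k_0})$ is invariant under $\gamma$. It is also
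invariant under $\tau\mapsto\tau+P$, and these transformations generate the action
of $\Gamma(P)$.

Thus $\Theta(\gamma w)$ has period $P$ in $w$ for every $\gamma\in SL_2(\Z)$. Compare
$\log|\Theta(\gamma w)|$ at $w=inP$ and $w=(1+i)nP$ as $n\to\infty$, using
\eqref{cusp}. The polynomials contribute only $O(\log n)$, and we find
\[
\im\mathcal V(a,c+k_1Ma)=\im\mathcal V(a,c+k_0Ma).
\]
So $\im\mathcal V(a,c)$ has period $(k_1-k_0)M$ in $c$, where $k_1-k_0\le\kappa$.
Together with \eqref{order}, this shows that $M\lcm(1,\dots,8M\kappa^2)$ is a period
of $\mathcal V(a,c)$. Lemma~\ref{period} completes the proof.
\end{proof}

\subsection{The algorithm}
\begin{proof}[Proof of Corollary~\ref{algorithm}]
The system \eqref{system} is found by linear algebra, and it gives the number
$s\ge\kappa$ of Lemma~\ref{list}. The constants of Lemma~\ref{cone} are found by
Tarski's decision procedure. Every other constant in \S\ref{trans}, in
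Theorem~\ref{local} (for $F=F_\mu$ and the first list) and in Lemma~\ref{zero}
comes from an explicit estimate, and so is computable.

Consider a combination of series \eqref{F}, possibly from different families,
with Laurent polynomial coefficients over a cyclotomic field. After clearing
denominators and passing to coordinates in an integral basis, Lemma~\ref{zero}
with $m=0$ and $p_0=1$ gives a computable number of coefficients which decide
whether the combination is zero. By \eqref{euler}, each $\Pi_\varepsilon$ is itself
a series \eqref{F}, so it may be included.

Given $F_\mu$, first test whether it is zero. If it is not, divide by its leading
term. Put $P_0=M\lcm(1,\dots,8Ms^2)$, and find the exponents
$\varepsilon(1),\dots,\varepsilon(P_0)$ in the product expansion of the quotient. By
Theorem~\ref{modulus}, their periodic extension is the only candidate. If they
are integers, test it. If it is correct, then for each companion enumerate the
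possible expressions over $\Q(\zeta)(q)$ and test them in turn. This search ends,
by Theorem~\ref{main}.
\end{proof}

\section{Conclusion}\label{concl}
Theorem~\ref{main} guarantees the companions but says nothing about the rational
functions that appear in them. In the classical examples they are single powers
of $q$ or short polynomials. It would be useful to know when they can be chosen
with nonnegative coefficients, since that is the case in which one expects a
partition theorem.

The first bound in Theorem~\ref{modulus} is surely far too large, and the
algorithm of Corollary~\ref{algorithm} is not practical. One may ask whether the
modulus is bounded by a polynomial in $M$ and $\kappa$.

When $2k+1$ is composite, the sets of $k$ identities in \cite{An,Si} split into
several classes of companions. Theorem~\ref{modular} connects such classes
whenever they occur in the same representation of $\Gamma_1(M)$. It does not
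explain why one space $V$ can hold both symmetric and asymmetric products, as
happens modulo $9$.

Finally, the proof uses the hypergeometric form of the sum. Difference conditions
on partitions give $q$-difference equations directly~\cite{Ba}, with no multisum
in sight. Whether product formulas for such partitions must also have companions
is left open.

\end{document}
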